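\documentclass[a4paper,10pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ve}{\varepsilon}
\newcommand{\II}{\mathrm{I\!I}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\TCD}{\mathsf{TCD}}
\newcommand{\TMCP}{\mathsf{TMCP}}
\newcommand{\RCD}{\mathsf{RCD}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title{Timelike non-branching of Lorentzian Ricci limit spaces and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

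\begin{abstract}
We prove that timelike geodesics do not branch in limits of smooth globally hyperbolic spacetimes of fixed dimension whose timelike Ricci curvature is uniformly bounded below. The sequence may collapse, and the limit need not be a manifold. This is the Lorentzian counterpart of Deng's non-branching theorem for Ricci limit spaces.
\\The result follows from an inequality between the time separations of five points: if two almost maximizing timelike curves share an initial arc, then one can later pass from one to the other at a cost which is linear in their defects. The constants depend on the spacetime only through its dimension and the Ricci bound.
\\As an application, the non-branching hypothesis in the synthetic theory of Cavalletti and Mondino holds automatically on limits of smooth spacetimes.
\end{abstract}

\tableofcontents

\section*{Introduction}

This paper has two aims. The first is to prove a quantitative unique continuation property for timelike geodesics under a lower bound on the timelike Ricci curvature. The second is to deduce that limits of spacetimes with such a bound are timelike non-branching.

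Unless stated otherwise, a spacetime $(M^n,g)$ is smooth and globally hyperbolic, of dimension $n\ge2$ and signature $(-,+,\dots,+)$. Its time separation is denoted by $\tau$. We write $\Ric\ge K$ if $\Ric(v,v)\ge K$ for all \emph{unit timelike} vectors $v$, so that $\Ric\ge0$ is the strong energy condition.

\subsection*{Motivations}

Cavalletti and Mondino \cite{CM} introduced the synthetic timelike Ricci bounds $\TCD^e_p(K,N)$ and $\TMCP^e(K,N)$ on the Lorentzian pre-length spaces of Kunzinger and S\"amann \cite{KS}. Their theory has two halves. The first shows that the bounds pass to limits, and thus produces singular examples from sequences of smooth spacetimes. The second contains the solution of the Monge problem, the localization theorem and a sharp Hawking singularity theorem. It assumes in addition that the space is \emph{timelike non-branching}. Non-branching by itself is not preserved under limits, so the second half does not directly apply to the examples produced by the first. In \cite[Remark 5.15]{CM} the authors predict that non-branching follows from the curvature bound whenever the space is infinitesimally Minkowskian in a suitable sense. Limits of smooth spacetimes are the basic case of this prediction.

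In Riemannian signature, Rajala and Sturm \cite{RS} proved an almost everywhere form of non-branching. The statement for \emph{all} geodesics was obtained by Deng \cite{Deng} for $\RCD(K,N)$ spaces, and it was new also for Ricci limit spaces. His proof builds on the work of Colding and Naber \cite{CN} and relies on the heat flow and on analysis on metric balls. A spacetime has no direct substitute for these tools. There are also real differences between the two signatures. Gigli, Graf, McCann, Ohanyan, Woolgar and Zanardini \cite{GGMOWZ} showed that the direct analogue of the Cheeger--Colding almost splitting theorem \cite{CC} fails, already for Schwarzschild spacetimes of small mass.

Timelike non-branching is known under lower bounds on the timelike \emph{sectional} curvature \cite{KS}. Under Ricci bounds it has been checked for special limits: by Ketterer \cite{Ket} for generalized cones over Riemannian Ricci limits, where it reduces to Deng's theorem, and by Mondino, Ryborz and S\"amann \cite{MRS} for impulsive gravitational waves. Here we prove it for arbitrary limits.

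\subsection*{Outline of the content of the paper}

\subsubsection*{The five-point inequality}

The \emph{excess} of a chain $x_0\ll\dots\ll x_k$ is
\[
E(x_0,\dots,x_k):=\tau(x_0,x_k)-\sum_{i=1}^k\tau(x_{i-1},x_i)\ \ge 0 .
\]
It vanishes exactly when the points lie on a maximizing geodesic.

\begin{theoremA}[Five-point inequality]
For all $n\ge2$, $K\in\R$ and $\delta,D>0$ there are $\ve_0,C>0$ with the following property. Let $(M^n,g)$ be a globally hyperbolic spacetime with $\Ric\ge K$. Let $o\ll x\ll y\ll z$ and $x\ll q$ be points such that
\[
\tau(o,x)>\delta,\qquad \tau(y,z)>\delta,\qquad \tau(x,y)<D,\qquad \tau(x,q)>\tau(x,y)+\delta,
\]
and $E(o,x,y,z)+E(o,x,q)<\ve_0$. Then $y\ll q$ and
\[
E(o,x,y,q)\le C\,\big(E(o,x,y,z)+E(o,x,q)\big).
\]
\end{theoremA}

Nothing is assumed about volumes, injectivity radii, the full curvature tensor, or the position of the light cones relative to a background metric. The linear rate is optimal, since $E(o,x,y,q)\ge E(o,x,q)$.

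\subsubsection*{Non-branching of limit spaces}

Theorem A involves only finitely many values of $\tau$, so it passes to limits of a very weak kind.

\begin{definition*}[Lorentzian Ricci limit space]
Let $X$ be a topological space with a function $\tau:X\times X\to[0,\infty)$, and write $x\ll y$ if $\tau(x,y)>0$. We call $X$ a \emph{Lorentzian Ricci limit space} if there are $n$ and $K$ such that the following holds. For all $x_1,\dots,x_k\in X$ and $\eta>0$, some globally hyperbolic spacetime $(M^n,g)$ with $\Ric\ge K$ contains points $x_1',\dots,x_k'$ with $|\tau_g(x_i',x_j')-\tau(x_i,x_j)|<\eta$ for all $i,j$.
\end{definition*}

This includes the measured limits of \cite{CM}, the Gromov--Hausdorff limits of Minguzzi and Suhr \cite{MiSu}, and the $C^0$ limits of \cite{MRS}. Following \cite[Definitions 1.5 and 1.10]{CM}, a \emph{timelike geodesic} of $X$ is a continuous curve $\gamma:[0,1]\to X$ with $\tau(\gamma_s,\gamma_t)=(t-s)\tau(\gamma_0,\gamma_1)>0$ for all $s<t$. The space is \emph{timelike non-branching} if two timelike geodesics which agree on a non-trivial initial or final interval must coincide.

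\begin{theoremB}[Timelike non-branching]
Let $X$ be a Lorentzian Ricci limit space satisfying one of the following separation axioms:
\begin{enumerate}
\item[(i)] $\ll$ is contained in a closed partial order $\le$;
\item[(ii)] $X$ is Hausdorff, $\tau$ is lower semicontinuous, and $x\mapsto(\tau(x,\cdot),\tau(\cdot,x))$ is injective.
\end{enumerate}
Then $X$ is timelike non-branching.
\end{theoremB}

Axiom (i) is part of global hyperbolicity, and (ii) holds in the spaces of \cite{MiSu}. Their only role is to exclude duplicated points. Our proof uses the smooth approximating spacetimes, and we make no claim about abstract $\TCD^e_p(K,N)$ spaces.

\subsubsection*{Strategy of the proof}

The excess function $e=E(p,\cdot,q)$ has spacelike gradient and satisfies $\Box e\le C$. Thus it resembles a non-negative superharmonic function. This hidden ellipticity is familiar from the Lorentzian splitting theorem \cite{Esch,BGMOS}, and in Riemannian geometry the weak Harnack inequality for $e$ is a starting point of \cite{CN}. The difficulty is that the ellipticity degenerates where two families of geodesics cross with a large relative boost, and we have no pointwise bound on these boosts. We proceed in three stages.
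\begin{itemize}
\item In Section \ref{S:tubes} we compare the volumes of thin tubes $\{e<\eta\}$, uniformly in $\eta$. The proof is a De Giorgi iteration. It uses the fact that the relative boost of two distance functions can be integrated along the rays of either one.
\item In Section \ref{S:boost} we show that large boosts contribute a negligible part of these integrals in a thin tube. We add one space dimension, as in the classical Kaluza--Klein lift, so that the tube becomes the projection of a causal diamond. We foliate the core of the diamond by hypersurfaces of prescribed mean curvature, using the estimates of Bartnik \cite{Bartnik} (see also \cite{Gerhardt}). Along a geodesic the slope of the leaves solves a Burgers type equation, which we estimate with an entropy pair. The gain of integrability from the entropy flux is in the spirit of \cite{LPT}.
\item In Section \ref{S:five} we use the resulting approximate Cauchy--Schwarz inequality to run the De Giorgi--Moser method for $e$. A segment inequality modelled on \cite{CC} then gives Theorem A.
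\end{itemize}
Theorem B and its consequences are proved in Section \ref{S:appl}. The foliation is constructed in the Appendix.

\section{Preliminaries}

In Sections 1--3 we assume $\Ric\ge-(n-1)\kappa^2$ for some $\kappa\in(0,1]$. We write $I(x,y):=I^+(x)\cap I^-(y)$. The volume of a set $A$ is $|A|$, and integrals are taken with respect to volume unless indicated otherwise.

\subsection{Chains and almost maximizing curves}

We will use two elementary rules without comment. Deleting points from a chain does not increase its excess. Inserting a point $z$ between consecutive points $x,y$ increases the excess by exactly $E(x,z,y)$.

A future directed timelike broken geodesic $\gamma:[t_0,t_1]\to M$ of unit speed is \emph{$\ve$-maximizing} if $\tau(\gamma_{t_0},\gamma_{t_1})\le t_1-t_0+\ve$. In this case $t-s\le\tau(\gamma_s,\gamma_t)\le t-s+\ve$ for all $s<t$, and every chain on $\gamma$ has excess at most $\ve$.

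\subsection{Potentials and comparison}

A \emph{potential} with \emph{pole} $c$ is a function of the form $w=\mathrm{const}+\tau(c,\cdot)$ on $I^+(c)$ (past pole) or $w=\mathrm{const}-\tau(\cdot,c)$ on $I^-(c)$ (future pole). Its \emph{rays} are the timelike maximizers starting or ending at $c$. We recall some standard facts; see \cite{BEE,ES,McCann}.

A potential is locally Lipschitz, and smooth outside the cut locus, which has measure zero. The field $X_w:=-\nabla w$ is the future unit tangent of the rays. We denote by $\Phi^w_t$ the almost everywhere defined map which moves a point towards the pole by proper time $t$. In polar coordinates at $c$ the volume is $J(r,\xi)\,\dd r\,\dd\xi$, where $r$ is the time separation from the pole, and $J/\sinh^{n-1}(\kappa r)$ is non-increasing along each ray. This has the following consequences, with $C=C(n,D)$.
\begin{itemize}
\item For $0\le t\le D$ we have $J(r,\xi)\le CJ(r-t,\xi)$ whenever $r\ge2t$. Hence, for Borel $f\ge0$,
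\begin{equation}\label{E:compr}
\int_{\{r\ge2t\}}f\circ\Phi^w_t\le C\int f .
\end{equation}
\item Let $a\in M$ and $\theta\in(0,1)$. Let $b_\theta$ be the point at fraction $\theta$ of the maximizer from $a$ to $b$. Then, for every Borel set $A$,
\begin{equation}\label{E:MCP}
|\{b:\ 0<\tau(a,b)\le D,\ b_\theta\in A\}|\le C\theta^{-n}|A| .
\end{equation}
\item If $\psi\ge0$ is Lipschitz with compact support in the domain of $w$, then
\begin{equation}\label{E:box}
\mp\int X_w\psi\le(n-1)\int\Big(\kappa+\frac1r\Big)\psi ,
\end{equation}
with the upper sign for a past pole. Indeed, when one integrates by parts along a ray, the boundary term at the cut point has the favourable sign.
\end{itemize}

\subsection{The relative boost of two potentials}

For future unit timelike vectors $V,V'$ set $\omega(V,V'):=-g(V,V')-1\ge0$. Thus $1+\omega$ is the hyperbolic cosine of the angle between them. For potentials we write $\omega(w,w'):=\omega(X_w,X_{w'})$. Almost everywhere,
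\[
\omega(w,w')=X_w(w'-w)=X_{w'}(w-w').
\]

\begin{lemma}[Flux estimate]\label{L:flux}
Let $0<\ell\le1$ and let $w,w'$ be potentials defined on a Borel set $A$. Assume that $w'-w$ has oscillation at most $\eta$ on $A$, and that $A$ is at time separation at least $2\ell$ from the pole of $w$. Then, for Borel $k\ge0$,
\[
\int_A\omega(w,w')\Big(\int_0^\ell k\circ\Phi^w_t\,\dd t\Big)\le C(n)\,\eta\int k .
\]
In particular, if $\Phi^w_t(A)\subset A'$ for $0\le t\le\ell$, then $\int_A\omega(w,w')\le C(n)\,\eta\,|A'|/\ell$.
\end{lemma}

\begin{proof}
A ray of $w$ meets the domain of $w'$ in an interval, on which $w'-w$ is monotone. Hence $\int 1_A\,\omega(w,w')\,\dd r\le\eta$ on almost every ray. On such a ray,
\[
\int 1_A(r)\,\omega(r)J(r)\int_{r-\ell}^rk(r')\,\dd r'\,\dd r\le C\int k(r')J(r')\,\dd r'\int1_A\,\omega\,\dd r\le C\eta\int kJ\,\dd r' .
\]
Now integrate over the rays. For the last claim take $k=1_{A'}$.
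\end{proof}

If $u,v$ are potentials and $e=v-u$, then
\begin{equation}\label{E:ident}
\nabla e=X_u-X_v,\qquad X_ue=\omega(u,v),\qquad g(\nabla e,\nabla e)=2\,\omega(u,v).
\end{equation}
Two such gradients may span a timelike plane, so the Cauchy--Schwarz inequality can fail for them. The error is controlled by
\[
\bar\omega:=\min\{\omega,\omega^2\},\qquad R(u,v,w):=\bar\omega(u,v)+\bar\omega(u,w)+\bar\omega(v,w).
\]

\begin{lemma}[Approximate Cauchy--Schwarz inequality]\label{L:CS}
For any three potentials, almost everywhere on their common domain,
\begin{equation}\label{E:CS}
|g(X_v-X_u,X_w-X_u)|\le2\sqrt{\omega(u,v)\,\omega(u,w)}+3R(u,v,w).
\end{equation}
If moreover $e=v-u\ge\ve>0$, then for every $\alpha>0$
\begin{equation}\label{E:dlog}
|X_w\log e|\le(e+\alpha)\frac{\omega(u,v)}{e^2}+\frac{\omega(u,w)}{\alpha}+\frac{3R(u,v,w)}{\ve}.
\end{equation}
\end{lemma}

\begin{proof}
Put $a=\omega(u,v)$ and $b=\omega(u,w)$. The inner product in \eqref{E:CS} equals $a+b-\omega(v,w)$. If $\max\{a,b\}>1$, its absolute value is therefore at most $3R$. If $a,b\le1$, we split the vectors along $X_u$ and $X_u^\perp$ and obtain the bound
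\[
ab+\sqrt{a(a+2)\,b(b+2)}\le ab+\sqrt{ab}\,\Big(2+\frac{a+b}2\Big)\le2\sqrt{ab}+a^2+b^2 .
\]
This proves \eqref{E:CS}. For \eqref{E:dlog}, use $X_we=a-g(X_v-X_u,X_w-X_u)$ and $2\sqrt{ab}/e\le\alpha a/e^2+b/\alpha$.
\end{proof}

\section{Volume comparison for thin tubes}\label{S:tubes}

\subsection{A De Giorgi lemma along timelike geodesics}

\begin{lemma}\label{L:DG}
Let $\varrho$ be locally Lipschitz on an open subset of $M$ and set $A_\lambda:=\{\varrho<\lambda\}$. Assume that $A_2\ne\emptyset$ and that $A_3$ is relatively compact in the domain of $\varrho$. Let $B$ be a Borel set with $0<\tau\le D$ on $A_3\times B$. Assume that, for each $b\in B$, the potential $w_b:=-\tau(\cdot,b)$ satisfies
\begin{equation}\label{E:DGhyp}
\int_{A_\lambda}|X_{w_b}\varrho|\le\frac{\Lambda}{\lambda'-\lambda}\,|A_{\lambda'}|\qquad\text{for all }2\le\lambda<\lambda'\le3 .
\end{equation}
Then $|B|\le C(n,D,\Lambda)\,|A_3|$.
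\end{lemma}

\begin{proof}
We may assume $0<|B|<\infty$. Set $m(\lambda):=|A_\lambda|/|B|$ and note that $m(2)>0$. We derive a contradiction if $m(3)$ is small in terms of $n,D,\Lambda$.

Fix $2\le\lambda<\lambda'\le3$, let $\lambda''$ be their mean, and put $\theta:=(2Cm(\lambda'))^{1/n}\le1/2$, with $C$ from \eqref{E:MCP}. For each $a\in A_\lambda$, the points $b\in B$ with $b_\theta\notin A_{\lambda'}$ fill at least half of $B$. For such a pair, the maximizer from $a$ to $b$ reaches $\{\varrho=\lambda''\}$ within proper time $\theta\tau(a,b)$. Hence
\[
\lambda''-\lambda\le\int_0^{\theta\tau(a,b)}\big(1_{A_{\lambda''}}|X_{w_b}\varrho|\big)(\Phi^{w_b}_t a)\,\dd t
\]
for almost all such pairs. Integrating over $(a,b)$ and using \eqref{E:compr} and \eqref{E:DGhyp}, we get
\[
\tfrac12(\lambda''-\lambda)|A_\lambda||B|\le C\theta\,|B|\,\frac{|A_{\lambda'}|}{\lambda'-\lambda''},
\qquad\text{that is,}\qquad
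m(\lambda)\le\frac{C\,m(\lambda')^{1+1/n}}{(\lambda'-\lambda)^2}.
\]
Thus $m_j:=m(2+2^{-j})$ satisfies $m_{j+1}\le C4^jm_j^{1+1/n}$. If $Cm_0^{1/n}\le4^{-n}$, induction gives $m_j\le4^{-nj}m_0\to0$. This contradicts $m(2)>0$.
\end{proof}

\subsection{Comparison of tubes}

For $\tau(x,y)\ge1$ and $0<\eta\le1$, consider the central part of the tube between $x$ and $y$,
\[
Z(x,y;\eta):=\Big\{z\in I(x,y):\ E(x,z,y)<\eta,\ \ \min\{\tau(x,z),\tau(z,y)\}>\tfrac12\tau(x,y)-\tfrac14\Big\}.
\]
It is open and contains the midpoint of any maximizer from $x$ to $y$. The point of the next result is that the constant does not depend on $\eta$.

\begin{proposition}[Tube comparison]\label{P:tubes}
Let $B\subset I^+(y)$ be a Borel set such that $\tau(x,b)\le D$ and $E(x,y,b)\le\Lambda\eta$ for all $b\in B$. Then
\[
|B|\le C(n,D,\Lambda)\,|Z(x,y;\eta)| .
\]
The same holds if $B\subset I^-(x)$, with $\tau(b,y)\le D$ and $E(b,x,y)\le\Lambda\eta$ for all $b\in B$.
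\end{proposition}

\begin{proof}
By time reversal it suffices to prove the first claim. On $I(x,y)$ consider the potentials $u:=\tau(x,\cdot)-\frac12\tau(x,y)$ and $v:=\frac12\tau(x,y)-\tau(\cdot,y)$, and set
\[
\varrho:=3\max\{(v-u)/\eta,\,-4u,\,4v\}.
\]
Then $A_3=Z(x,y;\eta)$ is relatively compact in $I(x,y)$, and $\varrho=0$ at a midpoint. The maps $\Phi^u_t$ and $\Phi^v_t$ do not increase $v-u=E(x,\cdot,y)$, and they increase $-u$ and $v$ by at most $t$. So both send $A_\lambda$ into $A_{\lambda'}$ for $t\le(\lambda'-\lambda)/12$.

Let $b\in B$ and $w=w_b$. Up to additive constants, $w-u=E(x,\cdot,b)$ and $v-w=E(\cdot,y,b)$. At $z\in A_3$ both excesses are at most $E(x,z,y,b)\le(1+\Lambda)\eta$. We apply Lemma \ref{L:flux} along the rays of $u$ and of $v$, and obtain
\[
\int_{A_\lambda}\big(\omega(u,w)+\omega(v,w)\big)\le\frac{C\eta}{\lambda'-\lambda}|A_{\lambda'}| .
\]
On the other hand $X_wu=1+\omega(u,w)$ and $X_wv=1+\omega(v,w)$, so that
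\[
|X_w\varrho|\le12+12\,\big(\omega(u,w)+\omega(v,w)\big)/\eta .
\]
Hence \eqref{E:DGhyp} holds and Lemma \ref{L:DG} applies.
\end{proof}

\section{Non-concentration of boosts in thin tubes}\label{S:boost}

In this section we fix $\beta\in(0,1/8]$ and points $o\ll p\ll q_i$, $i=1,2$, such that
\[
\tau(o,p)\ge1,\qquad\tau(p,q_i)\ge1,\qquad\tau(o,q_i)\le D,\qquad E(o,p,q_i)\le\beta .
\]
Constants depend only on $n$ and $D$. Set
\[
\cT:=\bigcup_{i=1,2}\{x\in I(o,q_i):\ E(o,x,q_i)\le10\beta\}.
\]
A potential with pole $c$ is \emph{aligned at} $x$ if there is $i$ with the following two properties.
\begin{itemize}
\item $(p,c,x,q_i)$ for a past pole, or $(p,x,c,q_i)$ for a future pole, is a chain of excess at most $\beta$. We allow $c=p$ and $c=q_i$, deleting the repeated point.
\item $x$ is at time separation at least $2$ from each of $p$, $c$ and $q_i$.
\end{itemize}

\begin{proposition}[Non-concentration]\label{P:NC}
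If the potentials $w,w'$ are aligned at every point of a Borel set $A$, then
\[
\int_A\omega(w,w')\le C\beta\,|\cT|,\qquad\int_A\bar\omega(w,w')\le\frac{C\beta}{|\log\beta|}\,|\cT| .
\]
\end{proposition}

\subsection{A foliation with square integrable second fundamental form}

The next lemma is proved in the Appendix.

\begin{lemma}\label{L:fol}
Let $\hat M$ be a globally hyperbolic spacetime of dimension $n+1$ with $\Ric\ge0$ and time separation $\hat\tau$. Assume that it contains no compact spacelike hypersurface without boundary. Let $\hat o\ll\hat p\ll\hat q_i$, $i=1,2$, with $\hat\tau(\hat o,\hat p)\ge r>0$, and set
\[
\Omega:=\bigcup_iI(\hat p,\hat q_i),\qquad\Omega':=\bigcup_iI(\hat o,\hat q_i),\qquad\tau^-:=\hat\tau(\hat p,\cdot),\qquad\tau^+:=\max_i\hat\tau(\cdot,\hat q_i).
\]
Then there are an open set $O\subset\Omega$ and a smooth function $h:O\to\R$, with timelike gradient and increasing to the future, such that:
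\begin{enumerate}
\item[(a)] every point with $\tau^->r$ and $\tau^+>r$ lies in $O$ and satisfies $|h|<n/r$;
\item[(b)] the subsets $\{\tau^-\ge2r,\ h\le2n/r\}$ and $\{\tau^+\ge2r,\ h\ge-2n/r\}$ of $O$ are compact;
\item[(c)] the second fundamental form $\II$ of the level sets of $h$ satisfies $\int_O|\II|^2\le6n(n+1)r^{-2}|\Omega'|$.
\end{enumerate}
\end{lemma}

\subsection{An entropy estimate along geodesics}

Call a future directed maximizer $\sigma:[0,1]\to M$ of unit speed \emph{admissible} if, for some $i$,
\[
\tau(p,\sigma_0)\ge1,\qquad\tau(\sigma_1,q_i)\ge1,\qquad E(p,\sigma_0,\sigma_1,q_i)\le\beta .
\]
Admissible segments lie in $\cT$.

\begin{lemma}\label{L:entropy}
There is a Borel function $k:M\to[0,\infty]$ with $\int k\le C|\cT|$ such that the following holds. If two admissible segments $\sigma,\sigma'$ have a common endpoint, at which their tangents satisfy $\omega(V,V')>16\sqrt\beta$, then
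\[
\int_0^1\big(k(\sigma_t)+k(\sigma'_t)\big)\,\dd t\ge|\log\beta| .
\]
The common point may be the initial or the final point of either segment.
\end{lemma}

\begin{proof}
\textbf{Step 1.} Lifting the tube to a diamond.
\\Let $\hat M:=M\times\R$ with the metric $\hat g:=\exp(2s)(g+\dd s^2)$. This is the cone $\dd\rho^2+\rho^2g$, where $\rho=\exp(s)$. Its Ricci tensor is the pull-back of $\Ric-(n-1)g$. Timelike vectors of $\hat M$ project to timelike vectors of $M$, so $\hat M$ satisfies the strong energy condition. It is globally hyperbolic, being conformal to the product. It has no closed spacelike hypersurface, because the spacelike vector $\partial_s$ would be normal to it at a maximum of $s$.

We have $(x,s)\ll(x',s')$ if and only if $\tau(x,x')>|s-s'|$. If in addition $|s|,|s'|\le D+1$, then
\begin{equation}\label{E:tauhat}
\hat\tau\big((x,s),(x',s')\big)\ge\exp(-D-1)\sqrt{\tau(x,x')^2-(s-s')^2}.
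\end{equation}
We may therefore apply Lemma \ref{L:fol} with
\[
\hat o:=(o,\beta-\tau(o,p)),\quad\hat p:=(p,0),\quad\hat q_i:=(q_i,\tau(p,q_i)-8\beta),\quad r:=\tfrac12\exp(-D-1)\sqrt\beta .
\]
On $I(\hat o,\hat q_i)$ we have
\[
\tau(p,q_i)-8\beta-\tau(x,q_i)<s<\beta-\tau(o,p)+\tau(o,x).
\]
So $|s|\le D+1$, and for given $x$ the variable $s$ ranges in an interval of length at most $10\beta-E(o,x,q_i)$. Hence $|\Omega'|\le C\beta|\cT|$. By (c), the function
\[
k_0(x):=\int_{\{s:\,(x,s)\in O\}}|\II|^2\,\dd s
\qquad\text{satisfies}\qquad\int_Mk_0\le C|\cT| .
\]

Put $\zeta:=(s-\tau(p,x))/\beta$. Then $-8<\zeta<0$ on $\Omega$. If $x$ lies on an admissible segment, then
\begin{equation}\label{E:bands}
-8\le\zeta\le-1\ \Longrightarrow\ \tau^-\ge2r,\qquad\qquad-6\le\zeta\le0\ \Longrightarrow\ \tau^+\ge2r .
\end{equation}
Indeed, the radicand in \eqref{E:tauhat} has the form $\mu(2d-\mu)$ with $d\ge1$ and $\mu\in[\beta,8\beta]$. In the first case $d=\tau(p,x)$ and $\mu=-\beta\zeta$. In the second, $d=\tau(x,q_i)$ and $\mu=\beta(\zeta+8)-E(p,x,q_i)$. By (a), the points over $x$ with $\zeta\in[-4,-3]$ lie in $O\cap\{|h|<n/r\}$.

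\smallskip
\textbf{Step 2.} The slope of the leaves controls the boost.
\\For $(x,s)\in O$ and a future unit vector $V\in T_xM$ define
\[
m:=-\frac{\partial_sh}{Vh}\in(-1,1),\qquad\lambda:=\frac{1-m}\beta,\qquad\bar\lambda:=\min\{\max\{\lambda,1\},\beta^{-1/2}\}.
\]
Thus $mV+\partial_s$ is tangent to the level set of $h$. Since $\dd h$ is timelike, its restriction to $T_xM$ is $-c\,g(Y,\cdot)$, where $Y$ is a future unit vector and $c>|\partial_sh|$. It follows that $|m|\,(1+\omega(V,Y))<1$. If $\lambda\le\beta^{-1/2}$, then $m\ge1-\sqrt\beta$ and so $\omega(V,Y)\le2\sqrt\beta$. If this holds for two vectors $V,V'$, the triangle inequality in hyperbolic space gives $\omega(V,V')\le2(1+2\sqrt\beta)^2-2\le16\sqrt\beta$. Therefore
\begin{equation}\label{E:dich}
\omega(V,V')>16\sqrt\beta\quad\Longrightarrow\quad\log\bar\lambda(V)+\log\bar\lambda(V')\ge\tfrac12|\log\beta|\ \text{ at all points of $O$ over $x$.}
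\end{equation}

\textbf{Step 3.} A balance law for the slope.
\\Fix an admissible $\sigma$ and take $V=\dot\sigma$. The strip $P:=\{(\sigma_t,s)\}$ is totally geodesic in $\hat M$, with metric $\exp(2s)(\dd s^2-\dd t^2)$. The level curves of $h$ in $P\cap O$ are graphs $t=t(s)$ with $t'=m$. Up to sign, their curvature is
\[
\exp(-s)\big(t''(1-m^2)^{-3/2}+m(1-m^2)^{-1/2}\big).
\]
Its absolute value is at most $|\II|$. To see this, pair the curvature vector with the unit normal of the leaf, and recall that two unit timelike vectors have inner product at least $1$ in absolute value. Since $1-m^2\le2\beta\lambda$, we obtain
\begin{equation}\label{E:t''}
|t''|\le C(\beta\lambda)^{3/2}|\II|+2\beta\lambda .
\end{equation}

From now on we use on $P$ the coordinates $t$ and $z:=(s-t-\tau(p,\sigma_0))/\beta$. By admissibility, $0\le z-\zeta\le1$. In these coordinates,
\begin{equation}\label{E:dir}
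(1-\beta\mu)\partial_t+\mu\,\partial_z=(1-\beta\mu)V+\partial_s\qquad\text{for every }\mu\in\R,
\end{equation}
where $\partial_s$ is the coordinate field of $M\times\R$. The choice $\mu=\lambda$ gives the tangent of the level curves, so $(1-\beta\lambda)\partial_t\lambda+\lambda\,\partial_z\lambda=-t''/\beta$. Consider the locally Lipschitz vector field
\[
\Psi:=\int_1^{\bar\lambda}\big((1-\beta\mu)\partial_t+\mu\,\partial_z\big)\frac{\dd\mu}\mu=:\eta\,\partial_t+(\bar\lambda-1)\,\partial_z .
\]
Its coordinate divergence is almost everywhere equal to $-t''/(\beta\lambda)$ on $\{1<\lambda<\beta^{-1/2}\}$, and to zero elsewhere. The derivative of $h$ along \eqref{E:dir} is $\beta(\lambda-\mu)Vh$, which is non-negative for $\mu\le\lambda$. Together with \eqref{E:t''}, this gives
\begin{equation}\label{E:Psi}
\tfrac12\log\bar\lambda\le\eta\le\log\bar\lambda,\qquad|\operatorname{div}\Psi|\le C\big(1+\sqrt{\beta\bar\lambda}\,|\II|\big),\qquad\Psi h\ge0 .
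\end{equation}

\textbf{Step 4.} We claim that, both at $t=0$ and at $t=1$,
\begin{equation}\label{E:ends}
\int_{-4}^{-3}\log\bar\lambda\,\dd\zeta\le C\int_0^1\big(1+k_0(\sigma_t)\big)\,\dd t .
\end{equation}
Let $\chi$ be smooth and non-increasing, with $\chi=1$ on $(-\infty,n/r]$ and $\chi=0$ on $[2n/r,\infty)$. For the endpoint $t=1$ use the weight
\[
W:=t\,(-1-z)_+\,\chi(h).
\]
By \eqref{E:bands} and (b), it has compact support in $P\cap O$, and $-8<z\le-1$ there. In $\operatorname{div}(W\Psi)$ the term containing $\chi'$ is non-positive, because $\Psi h\ge0$. Hence, on the support of $W$,
\begin{align*}
\operatorname{div}(W\Psi)&\le\chi(h)\Big(7\log\bar\lambda-t(\bar\lambda-1)+Ct\big(1+\sqrt{\beta\bar\lambda}\,|\II|\big)\Big)\\
&\le C\big(1+|\log t|+\beta|\II|^2\big).
\end{align*}
In the last line we used $C\sqrt{\beta\bar\lambda}\,|\II|\le\bar\lambda/2+C^2\beta|\II|^2$ and $7\log\bar\lambda-t\bar\lambda/2\le7\log(14/t)$. We integrate in $(t,z)$, noting that $\beta\,\dd z=\dd s$ at fixed $t$. The left hand side yields $\int W\eta\,\dd z$ at $t=1$. There $W\ge1$ for $\zeta\in[-4,-3]$, and \eqref{E:ends} follows.

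For the endpoint $t=0$ use $W:=(1-t)(z+5)_+\,\chi(-h)$. On its support $\zeta\ge-6$ and $z<1$, so the support is again compact. Now the term containing $\chi'$ is non-negative, and the same computation gives
\[
-\operatorname{div}(W\Psi)\le C\big(1+|\log(1-t)|+\beta|\II|^2\big).
\]
Integrating, we obtain \eqref{E:ends} at $t=0$.

By \eqref{E:dich} and \eqref{E:ends}, the lemma holds with $k:=2C(k_0+1_{\cT})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:NC}]
An aligned potential with pole $c$ differs from $\tau(p,\cdot)$ by a constant plus $E(p,\cdot,c)$, or by a constant minus $E(p,c,\cdot)$. Hence $w'-w$ has oscillation at most $2\beta$ on $A$. For almost every $x\in A$, the segments $\{\Phi^w_tx\}_{0\le t\le1}$ and $\{\Phi^{w'}_tx\}_{0\le t\le1}$, oriented to the future, are admissible. They lie in $\cT$, so Lemma \ref{L:flux} gives the first inequality. By Lemma \ref{L:entropy}, almost everywhere on $A$,
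\[
\bar\omega(w,w')\le16\sqrt\beta\,\omega(w,w')+\frac{\omega(w,w')}{|\log\beta|}\int_0^1\big(k\circ\Phi^w_t+k\circ\Phi^{w'}_t\big)\,\dd t .
\]
We integrate over $A$ and apply Lemma \ref{L:flux} once along the rays of $w$ and once along those of $w'$. Since $\sqrt\beta\le C/|\log\beta|$, the second inequality follows.
\end{proof}

\section{Proof of the five-point inequality}\label{S:five}

\subsection{Propagation over a short interval}

\begin{proposition}\label{P:step}
There are $L\ge100$ and $\ve_1\in(0,1/(400L)]$, depending only on $n$, such that the following holds. Assume $\Ric\ge-(n-1)L^{-2}$ and $0<\ve\le\ve_1$. Let $\gamma,\tilde\gamma:[-L-2,L]\to M$ be $\ve$-maximizing curves which agree on $[-L-2,0]$. Then
\[
\tau(\gamma_{10},\tilde\gamma_L)\ge L-10-5L\ve .
\]
\end{proposition}

\begin{proof}
Constants $C$ depend only on $n$, while constants $C_L$ may also depend on $L$. We take $\ve_1$ small in terms of $n$ and $L$, and we fix $L$ in Step 5. Set
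\[
\alpha:=L\ve,\qquad o:=\gamma_{-L-1},\qquad p:=\gamma_{-L},\qquad y:=\gamma_{10},\qquad q:=\tilde\gamma_L,\qquad u:=\tau(p,\cdot)-L,
\]
\[
e:=E(p,\cdot,q)+\ve,\qquad e_1:=E(p,\cdot,y)+\alpha,\qquad e_2:=E(p,\cdot,\gamma_{40}).
\]
Then $v:=u+e$, $v_1:=u+e_1$ and $v_2:=u+e_2$ are potentials with future poles $q$, $y$ and $\gamma_{40}$. Let
\[
B:=Z(y,\gamma_{30};\alpha).
\]
It suffices to prove that
\begin{equation}\label{E:goal}
\text{there is }b\in B\text{ with }b\ll q\text{ and }e(b)<2\alpha .
\end{equation}
Indeed, then $y\ll q$ and $E(p,y,q)\le E(p,y,b)+E(p,b,q)\le4\alpha$. Hence $\tau(y,q)\ge2L-(L+10+\ve)-4\alpha$, which gives the claim.

\smallskip
\textbf{Step 1.} The relevant sets and their volumes.
\\On $I^+(p)\cap I^-(q)\cap I^-(y)$ define
\[
f:=\log\frac e\ve+\log\frac{e_1}\alpha,\qquad\varrho:=\max\{f,|u|\},\qquad A_\lambda:=\{\varrho<\lambda\}.
\]
Both summands of $f$ are non-negative, so $e<21\ve$ and $e_1<21\alpha$ on $A_3$. Inside $I(p,\gamma_{40})$ define
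\[
U_0:=\{e_2\le23\alpha,\ -3\le u\le24\},\qquad U:=\{e_2\le24\alpha,\ -5\le u\le25\},
\]
and let $U':=\{x\in U\cap I^-(q):e(x)<2\alpha\}$. For $a\in A_3$ and $b\in B$ we have
\begin{equation}\label{E:chain}
E(p,a,y,b,\gamma_{40},\gamma_L)\le23\alpha,\qquad\tau(a,y)>6,\qquad\tau(y,b)>9,\qquad u(b)<21 .
\end{equation}
Thus $15<\tau(a,b)<24$, all maximizers from $a$ to $b$ lie in $U_0$, and $A_3\subset U_0\cap U'$. On $U'$ the time separations from $p$ and to $q$ are at least $L/2$, and the one to $\gamma_{40}$ is at least $14$. In particular $A_3$ is relatively compact in the domain of $\varrho$, and $U'$ in the common domain of $e$ and $e_2$.

We use Section \ref{S:boost} with $q_1=q$, $q_2=\gamma_L$, $\beta=50\alpha$ and $D=2L+2$. We claim that
\begin{equation}\label{E:vols}
|U|\le C|B|,\qquad|B|\le C_L|A_2|,\qquad|\cT|\le C_L|B| .
\end{equation}
Indeed, each inequality in the next line is an instance of Proposition \ref{P:tubes}:
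\begin{gather*}
|U|\le C|Z(\gamma_{40},\gamma_{41};\alpha)|\le C|B|,\qquad|B|\le C_L|Z(\gamma_{-1},\gamma_0;\ve)|,\qquad
|\cT|\le C_L|Z(\gamma_{-L-2},o;\alpha)|\le C_L|B| .
\end{gather*}
The parameters $(D,\Lambda)$ are $(50,25)$ in the first group, $(50,2L)$ in the second, and $(3L,501)$ in the third. Moreover $Z(\gamma_{-1},\gamma_0;\ve)\subset A_2$, because $e\le3\ve$, $e_1\le2\alpha$ and $|u|\le1$ on this set. This proves \eqref{E:vols}.

For $a\in A_3$ and $b\in B$ let $w_a:=\tau(a,\cdot)$, $w_b:=-\tau(\cdot,b)$ and
\begin{align*}
G_a&:=\{x\in U_0\cap U':\ \tau(a,x)\ge7,\ E(p,a,x)\le23\alpha\},\\
G_b&:=\{x\in U_0\cap U':\ \tau(x,b)\ge7,\ E(p,x,b)\le23\alpha\}.
\end{align*}
Note that $A_3\subset G_b$. By \eqref{E:chain}, and since $E(p,\cdot,\gamma_L)\le25\alpha$ on $U$, the following potentials are aligned: $u,v,v_2$ on $U'$; $v_1$ on $A_3$; $w_a$ on $G_a$; and $w_b$ on $G_b$. Let $w,w'$ be two of these and let $G$ be a set on which both are aligned. Proposition \ref{P:NC} and \eqref{E:vols} give
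\begin{equation}\label{E:negl}
\int_G\Big(L\,\omega(w,w')+\frac{\bar\omega(w,w')}\ve\Big)\le\frac{C_L}{|\log\beta|}\,|A_2|\le|A_2| ,
\end{equation}
where the last inequality holds once $\ve_1$ is small. This is the only condition on $\ve_1$. From now on no constant depends on $L$.

\smallskip
\textbf{Step 2.} A Caccioppoli inequality.
\\Let $Q:=\omega(u,v)/e^2+\omega(u,v_1)/e_1^2$. We claim that
\begin{equation}\label{E:cacc}
\alpha\int_{A_\lambda}Q\le\frac C{\lambda'-\lambda}\,|A_{\lambda'}|\qquad\text{for }2\le\lambda<\lambda'\le3 .
\end{equation}
By \eqref{E:box} with $\kappa=1/L$, for non-negative Lipschitz functions $\psi$ supported in $\overline{U'}$ and $\psi_1$ supported in $\overline{A_3}$,
\begin{equation}\label{E:super}
-\int g(\nabla e,\nabla\psi)\le\frac CL\int\psi,\qquad-\int g(\nabla e_1,\nabla\psi_1)\le C\int\psi_1 .
\end{equation}
Let $\chi$ equal $1$ on $(-\infty,\lambda]$, equal $0$ on $[\lambda',\infty)$, and be affine in between. Put $F:=\chi(f)\chi(|u|)$. We take $\psi=F/e$ and $\psi_1=F/e_1$ and add the two inequalities. Using \eqref{E:ident}, $Le\ge\alpha$ and $e_1\ge\alpha$, we get
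\[
2\int FQ\le\frac C\alpha\int F+\int g(\nabla f,\nabla F).
\]
By \eqref{E:ident} and \eqref{E:CS},
\[
g(\nabla f,\nabla f)\ge-\frac{6R(u,v,v_1)}{\ve\alpha},\qquad|g(\nabla f,\nabla u)|\le\frac{\omega(u,v)+\omega(u,v_1)}\ve .
\]
Since $\chi'\le0$, it follows from \eqref{E:negl} that
\[
\alpha\int g(\nabla f,\nabla F)\le\frac1{\lambda'-\lambda}\int_{A_3}\Big(\frac{6R(u,v,v_1)}\ve+L\,\omega(u,v)+L\,\omega(u,v_1)\Big)\le\frac{C|A_2|}{\lambda'-\lambda}.
\]
As $|A_2|\le|A_{\lambda'}|$, this proves \eqref{E:cacc}.

\smallskip
\textbf{Step 3.} We improve the second bound in \eqref{E:vols} to
\begin{equation}\label{E:A3}
|B|\le C|A_3| .
\end{equation}
Fix $b\in B$ and let $w=w_b$. By \eqref{E:dlog} applied to $e$ and to $e_1$, on $A_3$ we have
\[
|X_w\varrho|\le|X_wf|+X_wu\le1+22\,\alpha Q+\frac{3\,\omega(u,w)}\alpha+\frac{3R(u,v,w)+3R(u,v_1,w)}\ve .
\]
The map $\Phi^u_t$ does not increase $e$ or $e_1$, so it sends $A_\lambda$ into $A_{\lambda'}$ for $t\le\lambda'-\lambda$. By \eqref{E:chain}, $w-u$ has oscillation at most $23\alpha$ on $A_3$. Lemma \ref{L:flux} thus gives $\int_{A_\lambda}\omega(u,w)\le C\alpha|A_{\lambda'}|/(\lambda'-\lambda)$. Together with \eqref{E:cacc} and \eqref{E:negl}, this verifies \eqref{E:DGhyp} with $\Lambda=C$. Lemma \ref{L:DG}, with $D=24$, yields \eqref{E:A3}.

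\smallskip
\textbf{Step 4.} A logarithmic estimate.
\\We claim that
\begin{equation}\label{E:log}
\int_{G_c}|X_{w_c}\log e|\le C|B|\qquad\text{for all }c\in A_3\cup B .
\end{equation}
For $t\le1$ the map $\Phi^u_t$ sends $U_1:=U\cap\{u\ge-4\}$ into $U$. Hence Lemma \ref{L:flux} and \eqref{E:vols} give
\begin{equation}\label{E:fluxU}
\int_{U_1}\omega(u,v_2)+\int_{G_c}\omega(u,w_c)\le C\alpha|B| .
\end{equation}
Choose $1$-Lipschitz functions $\chi_1,\chi_2$ with values in $[0,1]$ such that $F:=\chi_1(e_2/\alpha)\chi_2(u)$ equals $1$ on $U_0$ and vanishes outside $U_1$. Insert
\[
\psi:=F^2\Big(\frac1e-\frac1{2\alpha}\Big)_+ ,
\]
extended by zero, in the first inequality of \eqref{E:super}. Since $\psi\le1/\ve$, we obtain
\[
2\int_{U'}F^2\frac{\omega(u,v)}{e^2}\le\frac{C|U|}\alpha+2\int_{U'}\frac Fe\,|g(\nabla e,\nabla F)| .
\]
By \eqref{E:ident} and \eqref{E:CS},
\[
2\,\frac Fe\,|g(\nabla e,\nabla F)|\le F^2\frac{\omega(u,v)}{e^2}+\frac{4\,\omega(u,v_2)}{\alpha^2}1_{U_1}+\frac{6R(u,v,v_2)}{\ve\alpha}+\frac{2\,\omega(u,v)}\ve .
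\]
We absorb the first term and use \eqref{E:fluxU}, \eqref{E:negl} and $|A_2|\le|U|\le C|B|$. This gives
\[
\alpha\int_{U_0\cap U'}\frac{\omega(u,v)}{e^2}\le C|B| .
\]
Since $e<2\alpha$ on $U'$, the claim \eqref{E:log} follows from \eqref{E:dlog}, \eqref{E:fluxU} and \eqref{E:negl}.

\smallskip
\textbf{Step 5.} Conclusion.
\\Let $\phi:=\log\min\{e,2\alpha\}$, extended by $\log(2\alpha)$ outside $I^-(q)$. This function is locally Lipschitz on $I^+(p)\cap\{u<25\}$, because there $e<2\alpha$ forces $\tau(\cdot,q)\ge L/2$. Suppose that \eqref{E:goal} fails. Then
\[
\phi(b)-\phi(a)\ge\log(L/11)\qquad\text{for all }(a,b)\in A_3\times B .
\]
We bound this difference by the variation of $\phi$ along the maximizer from $a$ to $b$. Only the part of the maximizer in $U'$ contributes. By \eqref{E:chain}, this part lies in $G_b$ on the first half of the maximizer, and in $G_a$ on the second half. For almost all pairs the two halves are $\Phi^{w_b}_ta$ and $\Phi^{w_a}_tb$, with $0\le t\le\tau(a,b)/2\le12$. We integrate over $A_3\times B$, applying \eqref{E:compr} in the variable $a$ on the first half and in the variable $b$ on the second. By \eqref{E:log},
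\[
|A_3||B|\log\frac L{11}\le C\int_{b\in B}\int_{G_b}|X_{w_b}\log e|+C\int_{a\in A_3}\int_{G_a}|X_{w_a}\log e|\le C|B|^2 .
\]
With \eqref{E:A3} this gives $\log(L/11)\le C$, where $C$ depends only on $n$. Choosing $L$ so large that this is false, we obtain \eqref{E:goal}.
\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Theorem A]
Let $L$ and $\ve_1$ be as in Proposition \ref{P:step}. Multiplying $g$ by a large constant depending on $n,K,\delta$, we may assume $\Ric\ge-(n-1)L^{-2}$ and $\delta\ge L+2$. Let $\gamma$ be a unit speed concatenation of maximizers through $o,x,y,z$, with $\gamma_0=x$ and $\gamma_d=y$, where $d=\tau(x,y)$. Fix any small $\ve>E(o,x,y,z)+E(o,x,q)$. Then $\gamma$ is $\ve$-maximizing. Whenever $\gamma_t\ll q$, set
\[
\varphi(t):=\tau(o,q)-\tau(o,x)-t-\tau(\gamma_t,q).
\]
This function is non-decreasing, and $\varphi(0)\le\ve$.

Suppose that $t\in[0,d]$, $\gamma_t\ll q$ and $\varphi(t)\le\ve'$, where $\ve\le\ve'\le\ve_1$. Then $\tau(\gamma_t,q)\ge\tau(x,q)-d-1>L$. Let $\tilde\gamma$ follow $\gamma$ from $o$ to $\gamma_t$, and then follow a maximizer to $q$. Both $\gamma$ and $\tilde\gamma$ are $\ve'$-maximizing and defined on $[t-L-2,t+L]$. Proposition \ref{P:step} gives $\tau(\gamma_{t+10},\tilde\gamma_{t+L})\ge L-10-5L\ve'>0$. By the reverse triangle inequality,
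\[
\gamma_{t+10}\ll q\qquad\text{and}\qquad\varphi(t+10)\le\varphi(t)+5L\ve'\le6L\ve' .
\]
Let $C:=(6L)^{1+D/10}$. If $C\ve\le\ve_1$, we can iterate from $t=0$ until $t>d$. We conclude that $y\ll q$ and $E(o,x,y,q)=\varphi(d)\le C\ve$. The theorem follows with $\ve_0=\ve_1/C$, by letting $\ve$ decrease to $E(o,x,y,z)+E(o,x,q)$.
\end{proof}

\section{Applications}\label{S:appl}

\subsection{Non-branching of Lorentzian Ricci limit spaces}

\begin{proof}[Proof of Theorem B]
\textbf{Step 1.} The five-point inequality holds in $X$.
\\Decrease $\ve_0$ so that $C\ve_0<\delta$. The hypotheses of Theorem A are strict inequalities between values of $\tau$. If five points of $X$ satisfy them, so do all sufficiently good approximations in smooth spacetimes. In the limit we get
\[
\tau(y,q)\ge\tau(o,q)-\tau(o,x)-\tau(x,y)-C\big(E(o,x,y,z)+E(o,x,q)\big).
\]
The reverse triangle inequality for chains passes to $X$ in the same way. Hence the right hand side exceeds $\delta-C\ve_0>0$, and $y\ll q$.

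\smallskip
\textbf{Step 2.} Geodesics which agree initially coincide.
\\Let $\gamma^1,\gamma^2$ be timelike geodesics which agree on $[0,\bar t\,]$, with $0<\bar t<1$. They have the same length. For $\bar t<s<t\le1$ apply Step 1 to
\[
(o,x,y,z,q)=(\gamma^1_0,\ \gamma^1_{\bar t},\ \gamma^1_s,\ \gamma^1_1,\ \gamma^2_t),
\]
with $\delta$ small and $D$ large. Both excesses vanish, so $\gamma^1_s\ll\gamma^2_t$. By symmetry, $\gamma^2_s\ll\gamma^1_t$.

Under (i), we let $s\uparrow t$ and obtain $\gamma^1_t\le\gamma^2_t\le\gamma^1_t$. Hence $\gamma^1_t=\gamma^2_t$.

Under (ii), let $\bar t<t<1$ and $a\in X$. Lower semicontinuity and the reverse triangle inequality give
\[
\tau(a,\gamma^1_t)\le\liminf_{s\uparrow t}\tau(a,\gamma^1_s)\le\tau(a,\gamma^2_t),\qquad
\tau(\gamma^1_t,a)\le\liminf_{s\downarrow t}\tau(\gamma^1_s,a)\le\tau(\gamma^2_t,a).
\]
By symmetry these are equalities. Thus $\gamma^1_t=\gamma^2_t$, and by continuity this holds also at $t=1$.

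The definition of Ricci limit space is invariant under time reversal, so backward branching is excluded as well.
\end{proof}

\begin{remark}[Role of the curvature bound]
Some curvature bound is needed. A flat two-dimensional cone of total angle greater than $2\pi$ is a limit of complete smooth surfaces. The static spacetime over it is therefore a limit of smooth globally hyperbolic spacetimes, and its timelike geodesics branch on the world line of the vertex.
\end{remark}

\subsection{The synthetic theory on measured limits}

As usual, we understand global hyperbolicity to include the antisymmetry of $\le$.

\begin{corollary}\label{C:CM}
Let $(M_j^n,g_j)$ be globally hyperbolic spacetimes with $\Ric\ge K$, each endowed with a constant multiple of its volume measure. Assume that they converge to a measured Lorentzian geodesic space $X$ in the sense of \cite[Theorem 3.13]{CM}. Then $X$ is timelike non-branching. Consequently, the following results of \cite{CM} apply to $X$ with $N=n$, without any further assumption on the space:
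\begin{itemize}
\item existence and uniqueness of optimal maps and of optimal dynamical plans (Theorems 3.20 and 3.21);
\item the disintegration and localization theorems (Theorems 4.17 and 4.18);
\item the sharp Hawking singularity theorem, and the timelike Bishop--Gromov, Poincar\'e and Bonnet--Myers inequalities (Theorem 5.6 and Propositions 5.7--5.10).
\end{itemize}
\end{corollary}

\begin{proof}
In this notion of convergence all the spaces embed, preserving $\tau$, into an ambient space with continuous time separation. The measures converge weakly, and the limit measure has full support in $X$. So each point of $X$ is a limit of points of $M_j$, and $X$ is a Lorentzian Ricci limit space. It is globally hyperbolic and its causal relation is closed \cite[Remark 3.14 and Proposition 1.6]{CM}. Theorem B(i) shows that it is timelike non-branching. By \cite[Theorems A.1 and 3.13]{CM}, both $X$ and its causal reverse satisfy $\TMCP^e(K,n)$. These are the assumptions on the space in the results listed.
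\end{proof}

\subsection{Gromov--Hausdorff limits and continuous metrics}

\begin{corollary}\label{C:other}
Let $(M_j^n,g_j)$ be globally hyperbolic spacetimes with $\Ric\ge K$.
\begin{enumerate}
\item If causal diamonds of $M_j$ converge to a bounded Lorentzian metric space $X$ in the Gromov--Hausdorff sense of \cite{MiSu}, then $X$ is timelike non-branching.
\item Assume that $M_j=M$ for all $j$, and that $\tau_{g_j}\to\tau_g$ pointwise for a continuous globally hyperbolic metric $g$ on $M$. Then $(M,g)$ is timelike non-branching.
\end{enumerate}
\end{corollary}

\begin{proof}
In the first case there are correspondences whose distortion of $\tau$ tends to zero, and Theorem B(ii) applies. In the second case the causal relation of $g$ is a closed partial order \cite{Saemann}, and Theorem B(i) applies.
\end{proof}

The second statement covers the locally uniform limits of uniformly globally hyperbolic metrics considered in \cite[Theorem 2.28]{MRS}, for which the convergence of the time separations is proved in \cite{MRS}. That theorem gives the weak condition $\mathsf{wTCD}^e_p(K,n)$ in the limit. Non-branching is the additional property used there, for impulsive waves, to obtain the full condition $\TCD^e_p(K,n)$ from a theorem of Braun \cite[Theorem 3.35]{Braun}.

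\appendix
\section{Appendix -- Construction of the foliation}

We prove Lemma \ref{L:fol}. The mean curvature $H$ of a spacelike hypersurface is the divergence of its future unit normal $\nu$.

We use the gradient estimate of Bartnik \cite[Theorem 3.1(iii)]{Bartnik}, see also \cite[Theorem 4.1]{ChGa}, in the following form. Let $\R\times S$ carry a smooth metric $-\phi^2\dd T^2+g_T$, and let $S_0\subset S$ be a compact smooth domain. Consider smooth spacelike graphs $T=f$ over $S_0$ with $f=0$ on $\partial S_0$ and $|f|\le T_1$, whose mean curvature is the restriction of a function $F$ on $[-T_1,T_1]\times S_0$. Then $\nu T$ is bounded by a constant which depends only on the metric, $S_0$, $T_1$ and $\|F\|_{C^1}$. Only the finiteness of this constant matters below.

\begin{proof}[Proof of Lemma \ref{L:fol}]
\textbf{Step 1.} Choice of the boundary.
\\The set $\Omega$ is open, connected and causally convex, hence globally hyperbolic. By \cite{BS} it splits as $\R\times S$, with metric $-\phi^2\dd T^2+g_T$ and with Cauchy level sets. We identify $S$ with $\{T=0\}$. It is connected, and non-compact by assumption.

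The closure of $\Omega\cap\{\tau^-\ge r\}$ in $\hat M$ is compact, and each of its points lies in the chronological future of a point of $\Omega$. So it lies in the future of a finite subset of $\Omega$. The time reverse of this statement holds for $\Omega\cap\{\tau^+\ge r\}$. Therefore there are $T_0>0$ and a compact connected smooth domain $S_0\subset S$, with non-empty boundary, such that in $\Omega$
\begin{equation}\label{E:T0}
T>-T_0\text{ on }\{\tau^-\ge r\},\qquad T<T_0\text{ on }\{\tau^+\ge r\},\qquad\tau^\pm<r\text{ on }S\setminus\operatorname{int}S_0 .
\end{equation}

\textbf{Step 2.} Existence of the leaves.
\\Let $T_1:=T_0+1$, and let $H_0$ be the mean curvature of $S$, extended independently of $T$. Choose $\Lambda$ so large that $H_0+\Lambda T$ increases along future timelike directions in $[-T_1,T_1]\times S_0$. Let $\psi$ be smooth, non-decreasing and zero on $[-T_0,T_0]$. Consider the Dirichlet problems
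\[
H=F\ \text{ on the graph of $f$},\qquad f=0\ \text{ on }\partial S_0,
\]
for the two families
\[
F=\psi(T)+\theta(H_0+\Lambda T),\quad0\le\theta\le1,\qquad\text{and}\qquad F=\psi(T)-h,\quad|h|\le3n/r .
\]
Here $h$ is a real parameter. We take $\pm\psi(\pm T_1)$ so large that each such $F$ exceeds the mean curvature of $\{T_1\}\times S_0$ on that slice, and is less than the mean curvature of $\{-T_1\}\times S_0$ on that one. Comparing mean curvatures at a touching point, a solution with $|f|\le T_1$ satisfies $|f|<T_1$.

At a solution, the linearization of $H-F$ in the normal variation $N\nu$ is
\[
\Delta N-\big(|\II|^2+\Ric(\nu,\nu)+\nu F\big)N .
\]
The coefficient in brackets is non-negative, so this operator is invertible under Dirichlet conditions. Bartnik's estimate makes the equation uniformly elliptic, and then the standard estimates for quasilinear equations \cite[Chapters 6 and 13]{GT} bound all derivatives of $f$ up to the boundary. So the continuity method applies. We start from $f=0$ at $\theta=1$, continue to $\theta=0$, and then vary $h$. This yields smooth spacelike graphs $\Sigma_h=\{T=f_h\}$ with $H=\psi(T)-h$, depending smoothly on $h\in[-3n/r,3n/r]$.

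Their normal velocity $N$ solves
\begin{equation}\label{E:lapse}
-\Delta N+\big(|\II|^2+\Ric(\nu,\nu)+\psi'(T)\,\nu T\big)N=1,\qquad N=0\text{ on }\partial\Sigma_h .
\end{equation}
By the maximum principle, $N>0$ in the interior. So the interiors of the $\Sigma_h$ with $|h|<3n/r$ foliate an open set $O$. On $O$ the parameter $h$ is a smooth function with timelike gradient, increasing to the future.

\smallskip
\textbf{Step 3.} Proof of (a) and (b).
\\We claim that $\tau^-\le r$ on $\Sigma_h$ for $h\le-n/r$. Otherwise, by \eqref{E:T0}, $\tau^-$ has an interior maximum on $\Sigma_h$ with value greater than $r$, and $H\ge n/r$ at that point. A maximizer from $\hat p$ to this point maximizes the time separation from $\hat p$ to $\Sigma_h$. But by the Raychaudhuri equation it contains a focal point of $\Sigma_h$ within proper time $r$ from $\Sigma_h$, which is impossible. In the same way, $\tau^+\le r$ on $\Sigma_h$ for $h\ge n/r$.

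Extend $f_h$ by zero to $S$. Along each line $\R\times\{\xi\}$, $\tau^-$ is non-decreasing and $\tau^+$ is non-increasing. If both exceed $r$ at $(T,\xi)$, the claim and \eqref{E:T0} give $f_{-n/r}(\xi)<T<f_{n/r}(\xi)$. This proves (a).

The union of the $\Sigma_h$ with $-3n/r\le h\le2n/r$ is compact. Its closed subset $\{\tau^-\ge2r\}$ misses $\Sigma_{-3n/r}$, and in particular the common boundary of the leaves, so it is contained in $O$. This proves the first half of (b). The second half is symmetric.

\smallskip
\textbf{Step 4.} Proof of (c).
\\The outward derivative of $N$ on $\partial\Sigma_h$ is non-positive. Integrating \eqref{E:lapse} therefore gives $\int_{\Sigma_h}|\II|^2N\le\operatorname{Area}(\Sigma_h)$. By the coarea formula,
\[
\int_O|\II|^2\le\frac{6n}r\,\sup_h\operatorname{Area}(\Sigma_h).
\]
We finish with an area bound of the type proved in \cite{CM2}. Along a future timelike curve in $\Omega$, the function $T-f_h$ is strictly increasing near each of its zeros. Hence such a curve meets $\Sigma_h$ at most once, and by causal convexity $\Sigma_h$ is achronal in $\hat M$. Use polar coordinates at $\hat o$, and let $\rho(\xi)\ge r$ be the time at which the maximizing ray with direction $\xi$ meets $\Sigma_h$, if it does. These rays cover $\Sigma_h$ and are transverse to it. The area element of $\Sigma_h$ is $J(\rho,\xi)/|\hat g(\nu,\partial_\rho)|\le J(\rho,\xi)$. Since $J(t,\xi)/t^n$ is non-increasing in $t$,
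\[
\operatorname{Area}(\Sigma_h)\le\int J(\rho(\xi),\xi)\,\dd\xi\le\frac{n+1}r\int\!\!\int_0^{\rho(\xi)}J(t,\xi)\,\dd t\,\dd\xi\le\frac{n+1}r\,|\Omega'| .
\]
This proves (c).
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{Bartnik} R. Bartnik, \emph{Existence of maximal surfaces in asymptotically flat spacetimes}, Comm. Math. Phys. 94 (1984), 155--175.

\bibitem{BEE} J. K. Beem, P. E. Ehrlich and K. L. Easley, \emph{Global Lorentzian Geometry}, 2nd ed., Marcel Dekker, 1996.

\bibitem{BS} A. N. Bernal and M. S\'anchez, \emph{Smoothness of time functions and the metric splitting of globally hyperbolic spacetimes}, Comm. Math. Phys. 257 (2005), 43--50.

\bibitem{Braun} M. Braun, \emph{R\'enyi's entropy on Lorentzian spaces. Timelike curvature-dimension conditions}, J. Math. Pures Appl. 177 (2023), 46--128.

\bibitem{BGMOS} M. Braun, N. Gigli, R. J. McCann, A. Ohanyan and C. S\"amann, \emph{An elliptic proof of the splitting theorems from Lorentzian geometry}, arXiv:2410.12632.

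\bibitem{CM} F. Cavalletti and A. Mondino, \emph{Optimal transport in Lorentzian synthetic spaces, synthetic timelike Ricci curvature lower bounds and applications}, Camb. J. Math. 12 (2024), 417--534.

\bibitem{CM2} F. Cavalletti and A. Mondino, \emph{A sharp isoperimetric-type inequality for Lorentzian spaces satisfying timelike Ricci lower bounds}, arXiv:2401.03949.

\bibitem{CC} J. Cheeger and T. H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996), 189--237.

\bibitem{ChGa} P. T. Chru\'sciel and G. J. Galloway, \emph{Maximal hypersurfaces in asymptotically Anti-de Sitter spacetimes}, arXiv:2208.09893.

\bibitem{CN} T. H. Colding and A. Naber, \emph{Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications}, Ann. of Math. 176 (2012), 1173--1229.

\bibitem{Deng} Q. Deng, \emph{H\"older continuity of tangent cones in $\RCD(K,N)$ spaces and applications to nonbranching}, Geom. Topol. 29 (2025), 1037--1114.

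\bibitem{ES} P. E. Ehrlich and M. S\'anchez, \emph{Some semi-Riemannian volume comparison theorems}, Tohoku Math. J. 52 (2000), 331--348.

\bibitem{Esch} J.-H. Eschenburg, \emph{The splitting theorem for space-times with strong energy condition}, J. Differential Geom. 27 (1988), 477--491.

\bibitem{Gerhardt} C. Gerhardt, \emph{$H$-surfaces in Lorentzian manifolds}, Comm. Math. Phys. 89 (1983), 523--553.

\bibitem{GGMOWZ} N. Gigli, M. Graf, R. J. McCann, A. Ohanyan, E. Woolgar and M. Zanardini, \emph{Almost-splitting of spacetimes under timelike sectional curvature bounds}, arXiv:2610.10051.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

\bibitem{Ket} C. Ketterer, \emph{Convergence of Lorentzian spaces and curvature bounds for generalized cones}, arXiv:2605.11271.

\bibitem{KS} M. Kunzinger and C. S\"amann, \emph{Lorentzian length spaces}, Ann. Global Anal. Geom. 54 (2018), 399--447.

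\bibitem{LPT} P.-L. Lions, B. Perthame and E. Tadmor, \emph{Kinetic formulation of the isentropic gas dynamics and $p$-systems}, Comm. Math. Phys. 163 (1994), 415--431.

\bibitem{McCann} R. J. McCann, \emph{Displacement convexity of Boltzmann's entropy characterizes the strong energy condition from general relativity}, Camb. J. Math. 8 (2020), 609--681.

\bibitem{MiSu} E. Minguzzi and S. Suhr, \emph{Lorentzian metric spaces and their Gromov--Hausdorff convergence}, Lett. Math. Phys. 114 (2024), article 73.

\bibitem{MRS} A. Mondino, V. Ryborz and C. S\"amann, \emph{Stability of synthetic timelike Ricci bounds under $C^0$-limits and applications to impulsive gravitational waves}, arXiv:2605.03172.

\bibitem{RS} T. Rajala and K.-T. Sturm, \emph{Non-branching geodesics and optimal maps in strong $\mathsf{CD}(K,\infty)$-spaces}, Calc. Var. Partial Differential Equations 50 (2014), 831--846.

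\bibitem{Saemann} C. S\"amann, \emph{Global hyperbolicity for spacetimes with continuous metrics}, Ann. Henri Poincar\'e 17 (2016), 1429--1455.

\end{thebibliography}

\end{document}
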